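# Convergence of upwind schemes to weak solutions of the compressible Navier–Stokes equations for physical adiabatic exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** Unconditional convergence of a numerical scheme to a weak solution of the time-dependent three-dimensional isentropic Navier–Stokes equations was known only for adiabatic exponents $\gamma>3$. We prove it for a lowest-order hybrid scheme on polytopal meshes, for all $\gamma>5/4$ in three dimensions and all $\gamma>1$ in two. We also prove that Karper's scheme converges for all $\gamma>d/2$, and for $\gamma>4/3$ with a suitable choice of its diffusion parameter. Both results cover monatomic gases ($\gamma=5/3$) and air ($\gamma=7/5$). No artificial pressure is used, and no bound on the numerical solutions is assumed.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d\in\{2,3\}$, be a bounded Lipschitz polytope and let $Q=(0,T)\times\Omega$. For $\mu>0$ and $\kappa\ge0$ we consider
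$$\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla\rho^\gamma=\mu\Delta u+\kappa\nabla\operatorname{div}u,\qquad u|_{\partial\Omega}=0.\tag{1.1}$$

### Previous results

Karper [3] proved that a Crouzeix–Raviart/upwind scheme on tetrahedral meshes converges to a weak solution if $\gamma>3$; see also [4]. He remarked that this restriction has no physical applications known to him, but "seems absolutely necessary to prove convergence of the method". For smaller exponents, the results known to me are of three kinds.

- For $1<\gamma<2$, schemes generate dissipative measure-valued solutions, and so converge to a strong solution as long as one exists [5, 6].
- For the stationary problem, a scheme converges to a weak solution when $\gamma>3/2$ [7].
- For the Navier–Stokes–Fourier system, a scheme converges to a weak solution if the numerical solutions are assumed uniformly bounded [8].

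Weak solutions exist for $\gamma>d/2$ [9, 10]. Two recent preprints go further in three dimensions. Hong, Peng and Zhu [11] treat $\gamma>4/3$ on the torus and state an extension to smooth bounded domains. Liu and Zhang [12] treat $\gamma>9/8$ on $\mathbb R^3$. Neither is a convergence result for a numerical scheme.

### What is new

Theorem 1 below replaces $\gamma>3$ by the ranges stated in the abstract. It also gives existence of weak solutions in bounded polyhedra with the no-slip condition for $5/4<\gamma\le4/3$, a range for which I know of no earlier result in bounded domains. The range $1<\gamma\le5/4$ in three dimensions is not covered.

### Method

We start from the idea used by Dauphin, Di Pietro, Droniou and Skouras [1] for incompressible flow with variable density. The velocity has one value per cell and one per face. Face values transport a piecewise constant density by upwinding, and products of cell values are admissible test functions in the mass equation. This gives an energy balance whose upwind dissipation controls the consistency errors.

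We put all the inertia on the cell values. The face equations then balance pressure jumps against viscous stresses alone. This yields the extra estimate that takes the hybrid scheme down to $5/4$.

Three further ingredients are needed.

1. Renormalizing the discrete mass equation leaves a defect that is only bounded in $L^1$. We handle it by truncating the momentum potential, in the spirit of Boccardo and Murat [15], and by a space-time div–curl argument.
2. For $\gamma\le3/2$ we test with gradients of convex functions in space-time, following Serre [13], and cap the Hessian, following [11]. Prescribing a determinant close to $1$ in $L^1$ raises the gain of density integrability from the $1/6$ of [11] to $1/4$.
3. The last step adapts the Lions–Feireisl argument [9, 10], written with Young measures as in [12].

## 2. The schemes and the theorem

We take a quasi-uniform sequence of polytopal meshes of size $h\le1$, regular in the sense of [2, Definition 1.9], and a time step $\tau\simeq h$ dividing $T$. Cells $K$ and faces $F$ satisfy $|K|\simeq h^d$ and $|F|\simeq h^{d-1}$, and each cell has boundedly many faces.

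For a face $F$ of $K$, let $n_{KF}$ be the outer normal and let $L$ be the cell across $F$. We put $L=K$ if $F\subset\partial\Omega$. Centroids are $x_K,x_F$, and mean values are $\pi_K,\pi_F$. We write $\|\cdot\|_a$ for the spatial $L^a$ norm. Constants in $\lesssim$ do not depend on $h$, on time, or on the levels $k,N$ used below.

A discrete velocity is a family $v=((v_K),(v_F))$ of vectors with $v_F=0$ on $\partial\Omega$. As a function, $v$ equals $v_K$ on $K$. Set
$$\nabla_hv|_K=\frac1{|K|}\sum_F|F|\,v_F\otimes n_{KF},\qquad \operatorname{div}_h=\operatorname{tr}\nabla_h,\qquad \delta_{KF}v=v_F-v_K-\nabla_hv|_K\,(x_F-x_K),$$
$$a_h(u,v)=\int_\Omega\big(\mu\nabla_hu:\nabla_hv+\kappa\operatorname{div}_hu\operatorname{div}_hv\big)+\frac\mu h\sum_{K,F}|F|\,\delta_{KF}u\cdot\delta_{KF}v .$$
We use two velocity spaces $V_h$.

- **(H)** The hybrid space of all discrete velocities.
- **(CR)** On conforming simplicial meshes, the subspace where $v_K=\frac1{d+1}\sum_Fv_F$. This is the Crouzeix–Raviart space, and $\delta_{KF}$ vanishes on it.

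Let $s=6$ if $d=3$, and let $s\in[2,\infty)$ be arbitrary if $d=2$. Besides inverse inequalities, we use the standard estimates [1, 2]
$$\|v\|_s^2\lesssim h^{-1}\sum_{K,F}|F||v_F-v_K|^2\simeq a_h(v,v),\qquad |F|\,|\pi_F\varphi-\pi_K\varphi|\lesssim\|\nabla\varphi\|_{L^1(K)}.\tag{2.1}$$
For $d=3$ and piecewise constant $f$, the embedding $BV\subset L^{3/2}$ applied to $f^4$ gives
$$\|f\|_6^2\lesssim\|f\|_1^2+h^{-1}\sum_{K,F}|F||f_K-f_L|^2.\tag{2.2}$$

### The scheme

A superscript $\circ$ denotes the previous time level, and $\partial_\tau f=(f-f^\circ)/\tau$. Write $m=\rho u$, $p=\rho^\gamma$, $w=w_{KF}=u_F\cdot n_{KF}$ and $w^\pm=\max(\pm w,0)$. Fix $\alpha\in[0,1)$ and define the fluxes
$$J_{KF}=w^+\rho_K-w^-\rho_L+h^\alpha(\rho_K-\rho_L),\qquad M_{KF}=w^+m_K-w^-m_L+h^\alpha(\rho_K-\rho_L)\frac{u_K+u_L}2 .$$
At each step, find a piecewise constant $\rho>0$ and $u\in V_h$ such that
$$|K|\partial_\tau\rho_K+\sum_F|F|J_{KF}=0\quad\text{for all }K,\tag{2.3}$$
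$$\sum_K\Big(|K|\partial_\tau m_K+\sum_F|F|M_{KF}\Big)\cdot v_K+a_h(u,v)-\int_\Omega p\operatorname{div}_hv=0\quad\text{for all }v\in V_h.\tag{2.4}$$
With (CR) this is Karper's scheme, his parameter being $\epsilon=1-\alpha$. The $n$-th iterate defines $(\rho_h,u_h)$ on $((n-1)\tau,n\tau]$.

Let $P(z)=z^\gamma/(\gamma-1)$ and $\mathcal E(\rho,m)=\int_\Omega\big(|m|^2/2\rho+P(\rho)\big)$. The data satisfy $\rho_0\ge0$ and $\mathcal E_0=\mathcal E(\rho_0,m_0)<\infty$. We allow any piecewise constant initial values such that
$$0<\rho_h^0\to\rho_0\text{ in }L^1,\qquad m_h^0\rightharpoonup m_0\text{ in }L^1,\qquad \limsup\mathcal E(\rho_h^0,m_h^0)\le\mathcal E_0 .$$
An example is $\rho^0_K=\pi_K\rho_0+h$, $m^0_K=\pi_Km_0$. We set $u^0_K=m^0_K/\rho^0_K$.

A *weak solution* is a pair $0\le\rho\in L^\infty(0,T;L^\gamma)$, $u\in L^2(0,T;H_0^1)$ with the following properties.

- The momentum equation holds with datum $m_0$, against test functions in $C_c^\infty([0,T)\times\Omega)$.
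- For $b(z)=z$, and for every $b\in C^1[0,\infty)$ that is constant near infinity,
$$\partial_tb(\rho)+\operatorname{div}(b(\rho)u)+(\rho b'(\rho)-b(\rho))\operatorname{div}u=0\tag{2.5}$$
holds with datum $b(\rho_0)$, against test functions in $C_c^\infty([0,T)\times\overline\Omega)$.
- For a.e. $t$, $\ \mathcal E(\rho,\rho u)(t)+\int_0^t\!\int_\Omega(\mu|\nabla u|^2+\kappa|\operatorname{div}u|^2)\le\mathcal E_0$.

**Theorem 1.** *The scheme has a solution for every $h$. Assume one of the following:*

1. *$\gamma>d/2$, with either space;*
2. *$d=3$ and $5/4<\gamma\le3/2$, with the space (H);*
3. *$d=3$ and $4/3<\gamma\le3/2$, with the space (CR) and $\alpha=0$.*

*Then every sequence of numerical solutions with $h\to0$ has a subsequence converging to a weak solution $(\rho,u)$ of (1.1), in the following sense:*
$$(\rho_h,\rho_hu_h)\to(\rho,\rho u)\ \text{ in }L^1(Q),\qquad (u_h,\nabla_hu_h)\rightharpoonup(u,\nabla u)\ \text{ in }L^2(Q),$$
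$$(\rho_h^\gamma,\ \rho_hu_h\otimes u_h)\to(\rho^\gamma,\ \rho u\otimes u)\ \text{ in }L^1_{\rm loc}(Q).$$

We drop the index $h$ until Section 6. Two elementary facts are used without comment. Convergence to zero in measure is preserved under multiplication by a sequence bounded in $L^1$. A sequence that is bounded in $L^a(Q)$ and tends to zero in measure tends to zero in $L^{r}(Q)$ for $r<a$.

## 3. Stability and the equations in divergence form

### 3.1 Energy and existence

Put $c_{KF}=w_{KF}^-+h^\alpha$, so that $J_{KF}=\rho_Kw+c_{KF}(\rho_K-\rho_L)$. For $b\in C^2(0,\infty)$, let $J^b_{KF}$ be the same flux with $b(\rho)$ in place of $\rho$, and let $b(x|y)=b(x)-b(y)-b'(y)(x-y)$. Multiplying (2.3) by $b'(\rho_K)$ gives, on $K$,
$$\partial_\tau b(\rho)+\frac1{|K|}\sum_F|F|J^b_{KF}+(\rho b'(\rho)-b(\rho))\operatorname{div}_hu=-R[b],\tag{3.1}$$
$$R[b]=\frac{b(\rho_K^\circ|\rho_K)}\tau+\frac1{|K|}\sum_F|F|\,c_{KF}\,b(\rho_L|\rho_K).$$
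Note that $R[b]\ge0$ for convex $b$, and that $|b''|\le CP''$ implies $|R[b]|\le CR[P]$.

Take $v=u$ in the left side of (2.4), subtract (2.3) tested with $|u_K|^2/2$, and use (3.1) with $b=P$. Since
$$M_{KF}-J_{KF}\frac{u_K+u_L}2=\tfrac12(w^+\rho_K+w^-\rho_L)(u_K-u_L),$$
the result is $\partial_\tau\mathcal E+\mathcal D$, where
$$\mathcal D=a_h(u,u)+\int_\Omega R[P]+\frac1{2\tau}\int_\Omega\rho^\circ|u-u^\circ|^2+\frac12\sum_{K,F}|F|\,w^-\rho_L|u_K-u_L|^2 .$$

For given $u$, (2.3) is a linear system with nonpositive off-diagonal entries and positive column sums. It therefore has a unique solution, which is positive and continuous in $u$. With this density, the left side of (2.4) at $v=u$ is at least $a_h(u,u)-\mathcal E^\circ/\tau$, which is positive for large $u$. Brouwer's theorem gives a solution of the scheme. Every solution satisfies
$$\partial_\tau\mathcal E+\mathcal D=0.\tag{3.2}$$

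Define $D(t)=(1+\mathcal D)^{1/2}$, $\rho_{KL}=\max(\rho_K,\rho_L)$, $\hat\rho=\max(\rho,\rho^\circ)$, and the piecewise constant functions
$$g_K=h^{-1}\max_F\big(|u_F-u_K|+|u_L-u_K|\big),\qquad u^*=1+|u|+hg,\qquad \rho^*_K=\max_F\rho_{KL}.$$
Thus $|u_F|$, $|u_L|$ and $c_{KF}$ are at most $u_K^*$. From (3.2), (2.1), $\tau\simeq h$ and the inverse inequality $h\|g\|_s\lesssim\|g\|_2$,
$$\int_0^TD^2\lesssim1,\quad D\lesssim h^{-1/2},\quad \|\rho^*\|_\gamma+\|\sqrt\rho\,u\|_2+\|m\|_{2\gamma/(\gamma+1)}\lesssim1,\quad \|g\|_2+\|u^*\|_s\lesssim D.\tag{3.3}$$
Since $P(x|y)\gtrsim\max(x,y)^{\gamma-2}|x-y|^2$, we also have
$$\sum_{K,F}|K|\Big(c_{KF}\rho_{KL}^{\gamma-2}|\rho_K-\rho_L|^2+w^-\rho_L|u_K-u_L|^2\Big)+\int_\Omega\Big(\hat\rho^{\gamma-2}|\rho-\rho^\circ|^2+\rho^\circ|u-u^\circ|^2\Big)\lesssim hD^2.\tag{3.4}$$
As $c_{KF}\ge h^\alpha$ and $\alpha<1$, it follows that
$$hg,\quad \max_F|\rho_K-\rho_L|,\quad \rho-\rho^\circ,\quad m-m^\circ\quad\text{tend to }0\text{ in measure on }Q.\tag{3.5}$$

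### 3.2 Divergence form

A tilde denotes the continuous, piecewise affine interpolant in time. All fields are extended by zero outside $\Omega$.

**Lemma 2.** *In the sense of distributions,*
$$\partial_t\widetilde{b(\rho)}+\operatorname{div}\big(b(\rho)u+e^b\big)+(\rho b'(\rho)-b(\rho))\operatorname{div}_hu=-R[b]\quad\text{in }(0,T)\times\mathbb R^d,\tag{3.6}$$
$$\partial_t\tilde m+\operatorname{div}\mathbb F=0\quad\text{in }Q,\qquad \mathbb F=m\otimes u+pI+E-S,\tag{3.7}$$
*where $S=\mu(\nabla_hu+\Sigma)+\kappa(\operatorname{div}_hu)I$. On each cell $K$,*
$$|e^b|\lesssim h|b(\rho)|g+\sum_Fc_{KF}|b(\rho_K)-b(\rho_L)|,\qquad |E|\lesssim\max_F|M_{KF}-m_K(u_K\cdot n_{KF})|+|m-m^\circ|.\tag{3.8}$$
*Moreover, with $\nabla u$ the distributional gradient of the piecewise constant function $u$,*
$$\|\Sigma\|_2\lesssim D,\qquad \|\Sigma\|_{H^{-1}(\mathbb R^d)}+\|\nabla_hu-\nabla u\|_{H^{-1}(\mathbb R^d)}\lesssim hD.\tag{3.9}$$

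*Proof.* By (2.1) and Hahn–Banach, there are fields $\mathbf r_{KF}$ on $K$ with $|\mathbf r_{KF}|\lesssim1$ and $|F|(\pi_F\varphi-\pi_K\varphi)=\int_K\mathbf r_{KF}\cdot\nabla\varphi$.

Let $f_{KF}$ be a conservative flux vanishing on $\partial\Omega$, and let $\mathbf f$ be any piecewise constant vector field. Then $\sum_{K,F}|F|f_{KF}\pi_F\varphi=0$, and $\sum_F|F|(\pi_F\varphi-\pi_K\varphi)n_{KF}=\int_K\nabla\varphi$. Hence
$$\sum_{K,F}|F|f_{KF}\,\pi_K\varphi=-\sum_K\int_K\Big(\mathbf f_K+\sum_F(f_{KF}-\mathbf f_K\cdot n_{KF})\mathbf r_{KF}\Big)\cdot\nabla\varphi.\tag{3.10}$$
Applied to $J^b$, this gives (3.6) and the bound on $e^b$. Applied to the entries of $u_F\otimes n_{KF}$, it gives the bound on $\nabla_hu-\nabla u$.

For (H), test (2.4) with $I_h\varphi=((\pi_K\varphi),(\pi_F\varphi))$, where $\varphi\in C_c^\infty(\Omega)^d$, and apply (3.10) to $M$. Since $\nabla_hI_h\varphi|_K=\pi_K\nabla\varphi$, the pressure term and the integral part of $a_h$ are reproduced exactly.

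On each cell, the functional $h^{-1}\sum_F|F|\delta_{KF}u\cdot\delta_{KF}I_h\varphi$ is bounded by $Cg_K\|\nabla\varphi\|_{L^1(K)}$ and vanishes for affine $\varphi$. It therefore equals $\int_K\Sigma:\nabla\varphi$, with $|\Sigma|\lesssim g$ and $\pi_K\Sigma=0$. Poincaré's inequality on cells gives the $H^{-1}$ bound.

For (CR), take $\Sigma=0$. The cell value of the test function is now the average of the $\pi_F\varphi$, which differs from $\pi_K\varphi$ by at most $Ch^{1-d}\|\nabla\varphi\|_{L^1(K)}$. This adds to $E$ a field of size at most $Ch^{1-d}\big||K|\partial_\tau m_K+\sum_F|F|M_{KF}\big|$. That field obeys (3.8), because $\tau\simeq h$ and $\sum_F|F|n_{KF}=0$. ∎

Write $e$ for $e^b$ when $b(z)=z$, and put $j_K=\sum_Fc_{KF}|\rho_K-\rho_L|$. We have the identity
$$M_{KF}-m_K(u_K\cdot n_{KF})=\big[\rho_K(u_F-u_K)\cdot n_{KF}+c_{KF}(\rho_K-\rho_L)\big]u_K+\big[w^-\rho_L-\tfrac12h^\alpha(\rho_K-\rho_L)\big](u_K-u_L).$$
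Consequently
$$|e|\lesssim h\rho g+j,\qquad |E|\lesssim h|m|g+h\rho^*g+\sum_Fw^-\rho_L|u_K-u_L|+j|u|+|m-m^\circ|.\tag{3.11}$$

### 3.3 The momentum potential

Fix an open set $U\Subset\Omega$ and $\psi\in C_c^\infty(\Omega)$ with $\psi=1$ near $\overline U$. Let $\nu=\mu+\kappa$, let $\mathcal R=\nabla^2\Delta^{-1}$ on $\mathbb R^d$, and set
$$\Phi=\Delta^{-1}\operatorname{div}(\psi\tilde m).$$
By (3.3), $\Phi$ is bounded in $L^\infty(0,T;W^{1,2\gamma/(\gamma+1)}(U))$. By (3.7),
$$\partial_t\Phi+\mathcal R:(\psi\mathbb F)=\Delta^{-1}\operatorname{div}(\mathbb F\nabla\psi).$$

Put $W=\nabla_hu+\Sigma-(\operatorname{div}_hu)I$ and $W_0=\nabla u-(\operatorname{div}u)I$. Then
$$\mathcal R:(\psi S)=\nu\psi\operatorname{div}_hu+\mu\mathcal R:(\psi W),\qquad \mathcal R:(\psi W_0)=u\cdot\nabla\psi-\mathcal R:(u\otimes\nabla\psi).$$
Define $Y=\mu\mathcal R:(\psi(W-W_0))$ and $\ell=\Delta^{-1}\operatorname{div}(\mathbb F\nabla\psi)+\mu\mathcal R:(\psi W_0)$. On $(0,T)\times U$ we obtain
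$$\partial_t\Phi+\mathcal R:(\psi\,m\otimes u)+p-\nu\operatorname{div}_hu=Y-\mathcal R:(\psi E)+\ell.\tag{3.12}$$
By (3.9), and because $\nabla\psi$ vanishes near $\overline U$,
$$\|Y\|_2\lesssim D,\qquad \|Y\|_{H^{-1}}\lesssim hD,\qquad \|\ell\|_{C^1(\overline U)}\lesssim D+\|E\|_1.\tag{3.13}$$

The next two sections prove the main estimate.

**Proposition 3.** *In each case of Theorem 1 there is $r>1$ such that $e\to0$ in $L^1(Q)$, $E\to0$ in $L^r(Q)$, and $p+\rho|u|^2$ is bounded in $L^r_{\rm loc}(Q)$.*

## 4. Proof of Proposition 3 for $\gamma>d/2$

Here we can take $s$ with $\frac{\gamma+1}{2\gamma}+\frac1s<1$. So there is $r\in(1,2)$ such that $u^*f$ is bounded in $L^r(Q)$ whenever $f$ is bounded in $L^\infty(0,T;L^{2\gamma/(\gamma+1)})$. By (3.8) and the definition of $M_{KF}$, this bounds $\rho|u|^2$, $e$ and $E$ in $L^r(Q)$. It also bounds $u^*|\nabla\Phi|$ in $L^r((0,T)\times U)$. By (3.5) and (3.11), $e$ and $E$ tend to zero in measure, hence in $L^r$ after decreasing $r$.

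It remains to treat the pressure. On $(0,T)\times U$, equation (3.12) reads
$$\partial_t\Phi+p=f,\qquad\text{with } f\text{ and }\Phi\text{ bounded in }L^r.$$
Let $0\le\zeta\in C_c^\infty((0,T)\times U)$, let $N\ge1$, and set $\Theta=\max(-N,\min(\Phi,N))$. The chain rule and the inequalities of Hölder and Chebyshev give
$$\int_{\{|\Phi|>N\}}\zeta p=\int_{\{|\Phi|>N\}}\big(\zeta f+(\Phi-\Theta)\partial_t\zeta\big)\lesssim N^{1-r}.\tag{4.1}$$

Let $k\ge1$ and $b(z)=b_1(z/k)$, where $b_1$ is smooth and nondecreasing, with $b_1=0$ on $[0,1]$ and $b_1=1$ on $[2,\infty)$. Then $|b''|\lesssim k^{-\gamma}P''$, so $\|R[b]\|_{L^1(Q)}\lesssim k^{-\gamma}$.

Put $\tilde b=\widetilde{b(\rho)}$ and $y=b(\rho)u+e^b$. We have $\tilde b+|\rho b'-b|\lesssim1$ and $|y|\lesssim u^*$. These three functions vanish outside a set of measure $O(k^{-\gamma})$. For fixed $h$ all fields in (3.6) are bounded, so we may test it with $\zeta\Theta$:
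$$\int_{\{|\Phi|\le N\}}\zeta\tilde b\,p=\int_{\{|\Phi|\le N\}}\zeta\big(\tilde bf+y\cdot\nabla\Phi\big)+\int\Theta\Big(\tilde b\,\partial_t\zeta+y\cdot\nabla\zeta-\zeta(\rho b'-b)\operatorname{div}_hu-\zeta R[b]\Big).$$
By Hölder's inequality the right side is $O(Nk^{-\gamma(1-1/r)})$. Choose $N=k^{\gamma(1-1/r)/2}$ and add (4.1). This gives $\int\zeta\tilde b\,p\lesssim k^{-\theta}$ for some $\theta>0$.

On each time step, $p$ is constant in time and the time average of $\tilde b$ is at least $b(\rho)/2$. If $\zeta=1$ near a compact set $Q'$, then for small $h$
$$\int_{Q'\cap\{\rho>2k\}}p\lesssim k^{-\theta}.$$
Summing over dyadic $k$ bounds $\rho$ in $L^{\gamma+\theta/2}(Q')$. ∎

## 5. Proof of Proposition 3 for $\gamma\le3/2$

In this section $d=3$ and we are in case 2 or case 3. Mesh-dependent bounds will control the largest densities, and convex test functions will control all lower levels.

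### 5.1 Mesh-dependent bounds

In case 2, test (2.4) with $v_K=0$ and $v_F=h(p_K-p_L)n_{KF}$. The inertial terms drop out. Both $\int p\operatorname{div}_hv$ and $a_h(v,v)$ are comparable to $h\sum|F||p_K-p_L|^2$, so this quantity is $O(D^2)$. Now apply (2.2) to $p$.

In case 3 we have $c_{KF}\ge1$. Apply (2.2) to $\rho^{\gamma/2}$ and use (3.4). The two results are
$$\|p\|_6\lesssim D/h\quad\text{(case 2)},\qquad\qquad \|p\|_3\lesssim D^2/h\quad\text{(case 3)}.\tag{5.1}$$

By inverse inequalities, $\|p\|_\infty\lesssim(D/h)^{3/2}$ in case 2 and $\|p\|_\infty\lesssim(D/h)^2$ in case 3. Also $\rho^{2-\gamma}=p^{2/\gamma-1}$, and this exponent is at most $3/5$ and $1/2$ respectively. Using $\|\rho\|_2^2\lesssim\|\rho^{2-\gamma}\|_\infty$ and $D\lesssim h^{-1/2}$, we get in both cases
$$\|\rho\|_\infty\lesssim(D/h)^{3/2},\qquad \|\rho\|_2\lesssim(D/h)^{1/2},\qquad \|\rho^{2-\gamma}\|_6\lesssim h^{-1}.\tag{5.2}$$

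Let $\hat u=u$ where $\rho\ge\rho^\circ$, and $\hat u=u^\circ$ elsewhere.

**Lemma 4.** *We have*
$$\|e\|_{L^1(Q)}+\|(\rho-\rho^\circ)\hat u\|_{L^1(Q)}+\|m-m^\circ\|_{L^1(Q)}\lesssim h^{1/2},\qquad \|E\|_{L^1(Q)}\lesssim h^{1/4}.$$
*Moreover $E\to0$ in $L^r(Q)$ for some $r>1$.*

*Proof.* By (5.2), $h\|\rho^*g\|_1\lesssim h^{1/2}D^{3/2}$ and $h\|mg\|_1\lesssim h\|\rho\|_\infty^{1/2}D\lesssim h^{1/4}D^{7/4}$. By Cauchy–Schwarz, (3.4) and $\gamma>6/5$,
$$\|j\|_1+\sum_{K,F}|K|w^-\rho_L|u_K-u_L|\lesssim h^{1/2}D\,\|u^*(1+\rho^*)\|_1^{1/2}\lesssim h^{1/2}D^{3/2}.$$
In the same way,
$$\|ju\|_1\lesssim h^{1/2}D\Big(\sum_{K,F}|K|(u_K^*)^3\rho_{KL}^{2-\gamma}\Big)^{1/2}.$$
If $K'\in\{K,L\}$ has the larger density, then $u_K^*\le1+|u_{K'}|+2hg_K$. So the last sum is at most a constant times
$$\|u^*\|_6^2\Big(\|\sqrt\rho\,(1+|u|)\|_2\,\|\rho^{3/2-\gamma}\|_6+h\|g\|_2\,\|\rho^{2-\gamma}\|_6\Big)\lesssim D^2(h^{-1/10}+D)\lesssim D^2h^{-1/2}.$$
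Here we used an inverse inequality and the boundedness of $\rho^{3/2-\gamma}$ in $L^5$, which holds because $\gamma\ge5/4$. Hence $\|ju\|_1\lesssim h^{1/4}D^2$.

For the time increments,
$$|m-m^\circ|\le\rho^\circ|u-u^\circ|+|\rho-\rho^\circ||\hat u|.$$
Both terms are $O(h^{1/2})$ in $L^1(Q)$, by Cauchy–Schwarz and (3.4). For the second term, use $\hat\rho^{2-\gamma}|\hat u|^2\le(1+\hat\rho)|\hat u|^2$ after the first time step. On the first step it is at most $|m|+|m^\circ|$ and contributes $O(\tau)$.

Integrating (3.11) in time proves the $L^1$ bounds. The majorant of $E$ in (3.11) is constant on space-time cells, so $\|E\|_{L^r(Q)}\lesssim h^{1/4-4(1-1/r)}$. ∎

### 5.2 Convex test functions

Place $Q$ inside a period cell of a fixed cubic torus $\mathbb T$ of dimension four. The next lemma is an anisotropic version of the barycentric transport construction in [11]. We give a direct proof.

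**Lemma 5.** *Let $\sigma\ge0$ be a bounded function on $\mathbb T$ with mean $1$, and let $\Lambda>I$ be a symmetric matrix. There is $\phi\in C^{1,1}(\mathbb T)$ such that $H=I+\nabla^2\phi$ satisfies*
$$0\le H\le\Lambda\ \text{ a.e.},\qquad \det H\ge\sigma\ \text{ a.e. on the set where }\Lambda-H\text{ is positive definite}.$$
*Moreover, $|\nabla\phi|$ is bounded by a constant depending only on $\mathbb T$.*

*Proof.* The last assertion holds for every periodic $\phi$ with $\nabla^2\phi\ge-I$.

Let $\Psi_0(z)=|z|^2/2$. Let $\mathcal C$ be the set of functions $\Psi$ on $\mathbb R^4$ such that $\Psi-\Psi_0$ is periodic and $0\le\nabla^2\Psi\le\Lambda$. In terms of the Legendre transform, a convex $\Psi$ belongs to $\mathcal C$ exactly when $\Psi^*-\Psi_0$ is periodic and $\Psi^*(y)-\frac12y\cdot\Lambda^{-1}y$ is convex. The functional
$$\mathcal J(\Psi)=\int_{\mathbb T}(\Psi-\Psi_0)\,\sigma+\int_{\mathbb T}(\Psi^*-\Psi_0)$$
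is unchanged by adding constants and is continuous under uniform convergence. By Arzelà–Ascoli it has a minimizer $\Psi\in\mathcal C$. Put $\phi=\Psi-\Psi_0$.

Let $G$ be a closed periodic set of points at which $\nabla\Psi$ is differentiable and $\Lambda-H$ is positive definite. For $a\in G$ set
$$\Pi_a(z)=\Psi(a)+\nabla\Psi(a)\cdot(z-a)+\tfrac12(z-a)\cdot\Lambda(z-a).$$
The function $\Pi_a-\Psi$ is convex and nonnegative. It vanishes at $a$ and has positive definite Hessian there, so it vanishes only at $a$. Hence $\Pi_a^*\le\Psi^*$. If equality holds at $y$, then the maximizer $z$ of $z\cdot y-\Pi_a(z)$ satisfies $\Pi_a(z)=\Psi(z)$. In that case $z=a$ and $y=\nabla\Psi(a)$.

Since $\Lambda>I$, we have $\Pi_a^*(y)\to-\infty$ as $|a|\to\infty$. So the maximum $\Gamma=\max_{a\in G}\Pi_a^*$ is attained. Therefore $\Gamma\le\Psi^*$, with strict inequality outside $\nabla\Psi(G)$. Also, $\Gamma-\Psi_0$ is periodic and each $\Pi_a^*$ has Hessian $\Lambda^{-1}$. For $\delta>0$ it follows that
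$$\Psi_\delta=\big(\max(\Psi^*,\Gamma+\delta)\big)^*\in\mathcal C .$$
We have $\Psi_\delta\le\Psi$ everywhere and $\Psi_\delta\le\Psi-\delta$ on $G$. Minimality gives, with integrals over one period,
$$\int_G\sigma\le\int_{\mathbb T}\Big(1-\frac{\Psi^*-\Gamma}\delta\Big)^+ .$$
Let $\delta\to0$ and use the area formula to get $\int_G\sigma\le|\nabla\Psi(G)|\le\int_G\det H$. Since $G$ was arbitrary, the lemma follows. ∎

### 5.3 The level-set estimate

Let $\omega=1$ in case 2 and $\omega=6/5$ in case 3. For $k\ge h^{-\omega}$, Chebyshev's inequality and (5.1) give
$$|\{\rho(t)>k\}|\lesssim D^6k^{-q_0},\qquad q_0=\begin{cases}6(\gamma-1)&\text{in case 2,}\\ 3\gamma-5/2&\text{in case 3.}\end{cases}\tag{5.3}$$
Choose $q>3/2$ such that
$$q\le q_0,\qquad \omega(q-\gamma)\le\tfrac14,\qquad \omega\big(q-\gamma+\tfrac{q-1}2\big)\le\tfrac12.\tag{5.4}$$
This is possible because, under our assumptions on $\gamma$, all three inequalities are strict at $q=3/2$.

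**Lemma 6.** *For $Q'\Subset Q$ and $1\le k\le h^{-\omega}$, we have $|Q'\cap\{\rho>k\}|\lesssim k^{-q}$.*

*Proof.* Put $\lambda=k^{q-\gamma}$ and $V=k^{(q-1)/2}$. The claim is trivial for bounded $k$, so assume $\lambda\ge4$. By (5.4),
$$\lambda^4\le k,\qquad \lambda\le h^{-1/4},\qquad \lambda V\le h^{-1/2},\qquad \lambda V^2\le h^{-1}.\tag{5.5}$$
The kinetic energy bound gives $|\{\rho>k,\ |u|>V\}|\lesssim k^{-q}$. It therefore suffices to bound
$$X=k^q|Z|,\qquad Z=Q'\cap\{\rho>k,\ |u|\le V\}.$$
Apply Lemma 5 in the variables $(t,x)$ with
$$\Lambda=\lambda\operatorname{diag}(V^2,1,1,1),\qquad \sigma=\frac{1+\lambda^4k^{\gamma-1}\mathbf 1_Z}{1+\varepsilon},\qquad \varepsilon=\frac{\lambda^4k^{\gamma-1}|Z|}{|\mathbb T|}\lesssim\frac X\lambda .$$
The blocks of $H$ satisfy $0\le H_{tt}\le\lambda V^2$, $|H_{tx}|\lesssim\lambda V$ and $0\le H_{xx}\le\lambda I$.

*Step 1: the spatial Hessian in $L^2$.* Where $\Lambda-H$ is singular, $\operatorname{tr}H\ge\lambda\ge4$. Elsewhere, $\operatorname{tr}H\ge4\sigma^{1/4}\ge4-\varepsilon$. Since $\operatorname{tr}H$ has mean $4$, we get $\int(\operatorname{tr}H-4)^+\lesssim\varepsilon$. Pointwise, $|H_{xx}|^2\lesssim1+\lambda(\operatorname{tr}H-4)^+$. Hence
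$$\|H_{xx}\|_{L^2(\mathbb T)}^2\lesssim1+\lambda\varepsilon\lesssim1+X.\tag{5.6}$$

*Step 2: a lower bound on $Z$.* Let $\mathbf u=(1,u)$ and
$$A=\rho\,\mathbf u\otimes\mathbf u+p\operatorname{diag}(0,1,1,1).$$
Then $A\ge0$ and $\det A=\rho p^3$. At points of $Z$ where $\det H\ge\sigma$,
$$A:H\ge4(\det A\det H)^{1/4}\ge4k^q(1+\varepsilon)^{-1/4}.$$
On $Z$ we also have, for $\xi=(\xi_0,\xi')$,
$$k^\gamma\big(V^{-2}\xi_0^2+|\xi'|^2\big)\le2k(\xi_0+u\cdot\xi')^2+3k^\gamma|\xi'|^2\le3\,\xi\cdot A\xi .$$
This says that $3A\ge k^q\Lambda^{-1}$. At points of $Z$ where $\Lambda-H$ is singular, it gives $3A:H\ge k^q\operatorname{tr}(\Lambda^{-1}H)\ge k^q$. Altogether,
$$\int_ZA:H\gtrsim X(1+X)^{-1/4}.\tag{5.7}$$

*Step 3: an upper bound.* By (3.6) and (3.7), the rows of
$$\mathsf A=\begin{pmatrix}\tilde\rho&(m+e)^{\top}\\ \tilde m&\mathbb F\end{pmatrix}$$
are divergence-free in $(t,x)$. By (3.3) and Lemma 4, $\mathsf A$ is bounded in $L^1(Q)$. Take $0\le\zeta\in C_c^\infty(Q)$ with $\zeta=1$ on $Q'$. Testing with $\zeta\nabla_{t,x}\phi$ gives $\int\zeta\,\mathsf A:H\lesssim1$. Moreover,
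$$A:H=\mathsf A:H+(\rho-\tilde\rho)H_{tt}+(m-\tilde m-e)\cdot H_{tx}+(S-E):H_{xx}.$$
By Lemma 4, (5.5) and (5.6), the last two terms have $L^1$ norm at most a constant times
$$\lambda Vh^{1/2}+\lambda h^{1/4}+(1+X)^{1/2}\lesssim(1+X)^{1/2}.$$

For the term with $H_{tt}$, note that $\rho-\tilde\rho\le\eta:=(\rho-\rho^\circ)^+$. Let $B=\{\eta>\rho/4\}$. By (3.4), $\int_B\rho^\gamma\lesssim h$. Since $\eta\le1+\rho^\gamma$ and $H_{tt}$ has mean $1$,
$$\int_B\eta H_{tt}\lesssim1+\lambda V^2h\lesssim1 .$$
Outside $B$, use $H_{tt}\le2\,\mathbf u\cdot H\mathbf u+2\lambda|u|^2$ if $|u|\le V$, and $H_{tt}\le\lambda V|u|$ if $|u|>V$. In both cases
$$\eta H_{tt}\le\tfrac12A:H+2\lambda V\eta|u|.$$
The first term is absorbed on the left. The second is bounded in $L^1(Q)$ by Lemma 4 and (5.5). Thus $\int\zeta A:H\lesssim(1+X)^{1/2}$.

Since $A:H\ge0$, comparison with (5.7) gives $X\lesssim(1+X)^{3/4}$. Hence $X\lesssim1$. ∎

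We can now finish the proof of Proposition 3. Let $Q'=I\times U\Subset Q$ and $3/2<q_1<q$. Lemma 6 and (5.3) give
$$\int_U\rho(t)^{q_1}\lesssim f(t)+D(t)^6,\qquad\text{with } f\text{ bounded in }L^1(I).$$
So $n(t)=D(t)+\|\rho(t)\|_{L^{q_1}(U)}$ satisfies $\int_In^{1/2}\lesssim1$.

Define $a>1$ by $1/a=\max(\gamma/q_1,\ 1/q_1+1/3)$. Then $\|p+\rho|u|^2\|_{L^a(U)}\lesssim n^3$, while $\|p+\rho|u|^2\|_1\lesssim1$. For $1<r<a$, interpolation gives
$$\int_U(p+\rho|u|^2)^r\lesssim n^{3a(r-1)/(a-1)} .$$
The exponent is at most $1/2$ when $r$ is close to $1$. Together with Lemma 4, this proves Proposition 3. ∎

## 6. Passage to the limit

We restore the index $h$ and extract subsequences freely. Overlines denote weak limits. Let $\rho,m,u$ be the weak limits of $\rho_h,m_h,u_h$. By (3.9), $\Sigma_h\rightharpoonup0$ and $\nabla_hu_h\rightharpoonup\nabla u$ in $L^2((0,T)\times\mathbb R^d)$. In particular $u\in L^2(0,T;H_0^1(\Omega))$. By (3.5), $\tilde\rho_h-\rho_h$ and $\tilde m_h-m_h$ tend to zero in $L^1(Q)$.

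### 6.1 The velocity

We use the following product lemma [9, Lemma 5.1]. Suppose that $f_h\rightharpoonup f$ in $L^a(Q)$ and $v_h\rightharpoonup v$ in $L^{a'}(Q)$, where $a'$ is the conjugate exponent. Suppose that $\partial_tf_h$ is bounded in $L^1(0,T;W^{-1,1})$ and that spatial translations of $v_h$ are equicontinuous in $L^{a'}$. Then $f_hv_h\to fv$ in distributions.

For $\varphi\in C_c^1(\mathbb R^d)$, the sequence $\varphi(u_h)$ is bounded in $L^\infty\cap L^1(0,T;BV)$. The lemma therefore applies to it, with $f_h=\tilde\rho_h$ or $f_h=\tilde m_h$. Computing the limit of $\rho_hu_h\varphi(u_h)$ in these two ways gives
$$\rho\,\overline{u\varphi(u)}=m\,\overline{\varphi(u)}\qquad\text{for all such }\varphi .$$
So the Young measure of $u_h$ is supported in $\{\xi:\rho\xi=m\}$. Hence $m=\rho u$, and $u_h\to u$ in measure on $\{\rho>0\}$. On $\{\rho=0\}$ we have $\rho_h\to0$ in $L^1$. Therefore
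$$\rho_h(u_h-u)\to0\quad\text{in measure on }Q.\tag{6.1}$$
Passing to the limit in (3.6) gives (2.5) for $b(z)=z$.

### 6.2 The effective viscous flux

Let $\mathcal B$ be the set of $b\in C^2[0,\infty)$ that are linear near $0$, with $b(0)=0$, and constant near infinity. Let $b\in\mathcal B$ and $b_h=b(\rho_h)$. Then $R_h[b]$ is bounded in $L^1(Q)$. By (3.5), (3.8) and (6.1),
$$\tilde b_h-b_h\to0\ \text{ in every }L^a(Q),\ a<\infty,\qquad b_hu_h+e_h^b-\tilde b_hu\to0\ \text{ in }L^{3/2}(Q).\tag{6.2}$$

We need the following form of Tartar's commutation lemma [16].

**Lemma 7.** *Let $\mathcal P$ be a Fourier multiplier on $\mathbb R^n$ whose symbol is homogeneous of degree zero and smooth off the origin. Let $\chi\in L^\infty$, and let $f_h\rightharpoonup0$ in $L^2$ with supports in a fixed ball. Then $\mathcal P(\chi f_h)-\chi\mathcal Pf_h\to0$ in $L^1_{\rm loc}$.*

*Proof.* Let $B$ be a large ball. For smooth $\chi$, the commutator has a kernel of size $O(|x-y|^{1-n})$, so it is compact on $L^2(B)$. In general, its norm from $L^2(B)$ to $L^{3/2}(B)$ is at most $C\|\chi\|_{L^6(B)}$. Approximate $\chi$ in $L^6(B)$. ∎

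**Proposition 8.** *For $b\in\mathcal B$, almost everywhere in $Q$,*
$$\overline{p\,b}-\overline p\;\overline b=\nu\big(\overline{b\operatorname{div}u}-\overline b\operatorname{div}u\big).\tag{6.3}$$

*Proof.* Put $\beta_h=\tilde b_h-\overline b$. By (3.6), $\int_\Omega\tilde b_h\varphi$ is bounded in $W^{1,1}(0,T)$ for each smooth $\varphi$. So along a subsequence,
$$\beta_h(t)\rightharpoonup0\quad\text{weakly-}*\text{ in }L^\infty(\Omega)\text{ for a.e. }t.\tag{6.4}$$

Fix $I\Subset(0,T)$ and $U\Subset\Omega$. By Proposition 3, every term of (3.12) is bounded in $L^r(I\times U)$ for some $r>1$. Let $\chi$ be a bounded measurable function with compact support in $I\times U$, such that $\chi u$ is bounded. We multiply (3.12) by $\chi\beta_h$ and integrate.

*(a) We claim that $\int\chi\beta_h(\partial_t\Phi_h+u\cdot\nabla\Phi_h)\to0$.*

Let $\mathbf u=(1,u)$, and let $\mathcal P$ be the orthogonal projection onto gradients in $\mathbb R^{1+d}$. Take $\zeta\in C_c^\infty(I\times U)$ equal to $1$ near $\operatorname{supp}\chi$. By (3.6) and (6.2), $\operatorname{div}_{t,x}(\zeta\tilde b_h\mathbf u)$ is the sum of two terms with fixed compact support. One is bounded in $L^1$, and the other is the divergence of a field tending to zero in $L^{3/2}$. Hence $\mathcal P(\zeta\tilde b_h\mathbf u)$ is precompact in $L^1_{\rm loc}$.

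Since $\zeta\beta_h\mathbf u\rightharpoonup0$ in $L^2$, we get $\mathcal P(\zeta\beta_h\mathbf u)\to0$ in $L^1_{\rm loc}$. Lemma 7 then gives $\mathcal P(\chi\beta_h\mathbf u)\to0$ in $L^1_{\rm loc}$. As $\chi\beta_h\mathbf u$ is bounded in $L^\infty$, this convergence holds in every $L^a_{\rm loc}$ with $a<\infty$. Therefore
$$\int\chi\beta_h\mathbf u\cdot\nabla_{t,x}\Phi_h=\int\mathcal P(\chi\beta_h\mathbf u)\cdot\nabla_{t,x}(\zeta\Phi_h)\to0 .$$

*(b) We claim that $\int\chi\beta_h\big(\mathcal R:(\psi\,m_h\otimes u_h)-u\cdot\nabla\Phi_h\big)\to0$.*

Since $\nabla\Phi_h=\mathcal R(\psi\tilde m_h)$, the integral equals
$$\sum_{i,l}\int\psi\big(m_{h,i}u_{h,l}\,\mathcal R_{il}(\chi\beta_h)-\tilde m_{h,i}\,\mathcal R_{il}(\chi u_l\beta_h)\big).$$
By (6.4), Lemma 7 applies at almost every time. By dominated convergence and interpolation, we may move $\chi$ and $\chi u_l$ outside $\mathcal R_{il}$, with errors tending to zero in every $L^a(Q)$, $a<\infty$. This leaves
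$$\int\psi\chi\,(m_h\otimes u_h-\tilde m_h\otimes u):\mathcal R\beta_h .$$
The first factor is bounded in $L^r$ and tends to zero in measure by (6.1). The second is bounded in every $L^a$ with $1<a<\infty$. The claim follows.

*(c) The right side of (3.12), multiplied by $\beta_h$, tends weakly to zero.*

The product is bounded in $L^r$, so it suffices to use smooth test functions $\zeta$. The term with $E_h$ tends to zero by Proposition 3. The term with $\ell_h$ tends to zero by (3.13), because (6.4) gives $\beta_h\to0$ in $L^a(I;C^1(\overline U)^*)$ for all $a<\infty$.

For $Y_h$, we have $Y_h\rightharpoonup0$ in $L^2$, so by (6.2) we only need $\int\zeta b_hY_h\to0$. Let $b_h^\sharp$ be the spatial mollification of $b_h$ at scale $h$. On $I\times U$, the functions $b_h-b_h^\sharp$ and $h\nabla b_h^\sharp$ are uniformly bounded. Their $L^1$ norms are at most
$$Ch\int_0^T\sum_{K,F}|F|\,|b(\rho_K)-b(\rho_L)|,$$
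which tends to zero by (3.5). So both tend to zero in $L^2(I\times U)$. By (3.13),
$$\Big|\int\zeta b_hY_h\Big|\lesssim\|\zeta(b_h-b_h^\sharp)\|_{L^2(Q)}+h\|\zeta b_h^\sharp\|_{L^2(0,T;H^1)}\to0 .$$

Together, (a), (b) and (c) give $\int\chi\beta_h(p_h-\nu\operatorname{div}_hu_h)\to0$. By (6.2), this proves (6.3) on each set $(I\times U)\cap\{|u|\le N\}$, and hence almost everywhere. ∎

### 6.3 The limit is renormalized

At each $(t,x)$, let $\varrho$ be a random variable whose law is the Young measure of $\rho_h$, and let $\varrho'$ be an independent copy. Write $\langle\cdot\rangle$ for expectation. Then $\rho=\langle\varrho\rangle$, and $\overline p=\langle\varrho^\gamma\rangle$ by Proposition 3. If $b\in\mathcal B$ and $0\le b'\le1$, then
$$\overline{p\,b}-\overline p\;\overline b=\tfrac12\big\langle(\varrho^\gamma-\varrho'^{\,\gamma})(b(\varrho)-b(\varrho'))\big\rangle\ge\tfrac12\big\langle|b(\varrho)-\overline b|^{\gamma+1}\big\rangle.\tag{6.5}$$
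The right side of (6.3) is the weak limit of $\nu(b_h-\overline b)\operatorname{div}_hu_h$. Its integral over $Q$ is therefore at most $C\big(\int_Q\langle|b(\varrho)-\overline b|^2\rangle\big)^{1/2}$. Since $\gamma+1>2$,
$$\int_Q\big\langle|b(\varrho)-\overline b|^{\gamma+1}\big\rangle\le C,\qquad\text{with }C\text{ independent of }b.\tag{6.6}$$

Let $T_k(z)=kT_1(z/k)$, where $T_1\in\mathcal B$ is concave, equals $z$ on $[0,1]$ and equals $2$ on $[3,\infty)$. Then $\overline{T_k}\to\rho$ almost everywhere. Fatou's lemma in (6.6) gives
$$\langle|\varrho-\rho|\rangle\in L^2(Q).\tag{6.7}$$

Extend the numerical solution to $-1<t<0$ by $\rho_h=\rho_h^0$, with zero velocity and zero error terms. Then (3.6) holds on $(-1,T)\times\mathbb R^d$. Since $|T_k''|\lesssim k^{1-\gamma}P''$, its limit for $b=T_k$ is
$$\partial_t\overline{T_k}+\operatorname{div}(\overline{T_k}u)=f_k+\mathfrak m_k,\qquad f_k=\overline{(T_k-\rho T_k')\operatorname{div}u},$$
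where $\mathfrak m_k$ is a measure of total variation $O(k^{1-\gamma})$.

Let $b\in C^1[0,\infty)$ be constant near infinity. Mollify this equation in space. Since $\overline{T_k}$ is bounded and $u\in L^2H^1$, the commutator tends to zero in $L^1$ [14, Lemma II.1]. Mollify also in time, apply the chain rule, and remove first the time mollification and then the space mollification. We find that $\overline{T_k}$ satisfies (2.5) with right side
$$b'(\overline{T_k})f_k+\mathfrak m_{k,b},$$
where the measure $\mathfrak m_{k,b}$ has total variation $O(\|b'\|_\infty k^{1-\gamma})$.

For large $k$, $b'(\overline{T_k})$ vanishes outside $G_k=\{\overline{T_k}\le k/2\}$. On $G_k$, the event $\varrho\ge k$ implies $T_k(\varrho)-\overline{T_k}\ge k/2$. Also $|T_k(z)-zT_k'(z)|\le2k\mathbf 1_{z\ge k}$. By Cauchy–Schwarz and (6.6),
$$\int_{G_k}|f_k|\lesssim\Big(\int_{G_k\cap Q}k^2\langle\mathbf 1_{\varrho\ge k}\rangle\Big)^{1/2}\lesssim k^{(1-\gamma)/2}.$$
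Letting $k\to\infty$ proves (2.5), including its initial datum.

### 6.4 Strong convergence

Choose $\vartheta_k\in\mathcal B$ vanishing near $0$, with $0\le\vartheta_k'\uparrow1$ on $(0,\infty)$. Define the convex function $B_k$ by $B_k''(z)=\vartheta_k'(z)/z$ and $B_k(0)=B_k'(0)=0$. Then $zB_k'-B_k=\vartheta_k$, and $B_k$ is a linear function plus an element of $\mathcal B$. By (2.5), for a.e. $t$,
$$\int_\Omega B_k(\rho(t))=\int_\Omega B_k(\rho_0)-\int_0^t\!\!\int_\Omega\vartheta_k(\rho)\operatorname{div}u .$$

On the other hand, $R_h[B_k]\ge0$. By (6.3) and (6.5), $\overline{\vartheta_k\operatorname{div}u}\ge\overline{\vartheta_k}\operatorname{div}u$. Integrating (3.6) and passing to the limit therefore gives, for a.e. $t$,
$$\int_\Omega\overline{B_k}(t)\le\int_\Omega B_k(\rho_0)-\int_0^t\!\!\int_\Omega\overline{\vartheta_k}\operatorname{div}u .$$
Subtracting, we obtain
$$0\le\int_\Omega\big\langle B_k(\varrho|\rho)\big\rangle(t)\le\int_Q\big|\vartheta_k(\rho)-\overline{\vartheta_k}\big|\,|\operatorname{div}u| .$$

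As $k\to\infty$, $|\vartheta_k(\rho)-\overline{\vartheta_k}|$ tends to zero pointwise and is dominated by the function in (6.7). So the right side tends to zero. The middle term is nondecreasing in $k$, so it vanishes for every $k$. Since $B_k''(z)\uparrow1/z$, this forces $\varrho=\rho$ almost surely. Thus $\rho_h\to\rho$ in measure.

Together with (6.1), (3.3) and Proposition 3, this gives all the strong convergences in Theorem 1. We can now pass to the limit in (3.7). Test functions that do not vanish at $t=0$ are allowed: we have $\tilde m_h(0)=m_h^0\rightharpoonup m_0$, and the bound on $p_h+\rho_h|u_h|^2$ in $L^\infty(0,T;L^1)$ excludes concentration at $t=0$. The energy inequality follows from (3.2) by Fatou's lemma and weak lower semicontinuity. This proves Theorem 1. ∎
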